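\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vw}{\vc{w}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

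\title{On non--uniqueness of almost Lipschitz solutions\\ to the compressible Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Lipschitz solution of the compressible Euler system is unique among entropy solutions. We show that uniqueness fails if the Lipschitz condition is relaxed by a power of the logarithm. For any smooth pressure law with $p'>0$, we find planar initial data, away from vacuum, that generate a continuum of solutions with $C^1$ density and with velocity in $C^\alpha\cap W^{1,q}$ for all $\alpha<1$, $q<\infty$. These solutions have bounded variation, contain no shocks, and conserve energy locally. Data of this kind are dense in $W^{1,q}$. The proof combines a cascade of vortex instabilities with a lifespan estimate for compressible flows that does not depend on the maximum of the vorticity.
\end{abstract}

\section{Introduction}
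\label{I}

The density $\vr=\vr(t,x)$ and the velocity $\vu=\vu(t,x)$ of a barotropic inviscid fluid in a bounded domain $\Omega$ obey the \emph{Euler system}
\begin{equation}\label{i1}
\begin{split}
\partial_t\vr+\Div(\vr\vu)&=0,\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)&=0,
\end{split}
\end{equation}
with the boundary and initial conditions
\begin{equation}\label{i2}
\vu\cdot\vc n|_{\partial\Omega}=0,\qquad \vr(0,\cdot)=\vr_0,\quad \vu(0,\cdot)=\vu_0 .
\end{equation}
Throughout the paper, $p\in C^\infty(0,\infty)$ and $p'>0$. An \emph{entropy solution} is a bounded weak solution satisfying, up to the initial time,
\begin{equation}\label{i3}
\partial_t\Big[\frac12\vr|\vu|^2+P(\vr)\Big]+\Div\Big[\Big(\frac12\vr|\vu|^2+P(\vr)+p(\vr)\Big)\vu\Big]\le0,\qquad P'(\vr)\vr-P(\vr)=p(\vr).
\end{equation}

By the theorem of Dafermos \cite{Daf} and DiPerna \cite{DiP}, a Lipschitz solution is the only entropy solution with its data. For general data, De Lellis and Sz\'ekelyhidi \cite{DS} disproved uniqueness by convex integration. Their method has since been applied to Riemann data \cite{CDK} and to sets of data that are dense in $L^q$, see \cite{BM,CVY,CF}. The solutions it produces can be very rough. Abbatiello and Feireisl \cite{AF} showed that a weak solution with non--increasing total energy may fail to be strongly continuous at each point of a prescribed countable dense set of times.

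This raises the question whether ill--posedness is only a by--product of roughness. One might hope that uniqueness returns for solutions of bounded variation, for Sobolev solutions, or above the Onsager exponent $1/3$, where energy is conserved \cite{FGSW}. To the best of our knowledge, the highest H\"older regularity in the literature at which entropy solutions are non--unique is $C^\alpha$, $\alpha<1/7$, due to Giri and Kwon \cite{GK} in three dimensions. Mao and Qu \cite{MQ} recently reached $\alpha<1/3$ for the velocity, without imposing \eqref{i3}.

We show that none of these regularity assumptions helps. Uniqueness fails among solutions that belong to every $C^\alpha$, $\alpha<1$, and every $W^{1,q}$, $q<\infty$, in space and time. The initial state is a stationary vortex made of concentric rings shrinking to a point. Each ring is unstable, and its instability sets off that of the next larger ring. The delays are summable, so a disturbance arrives from infinitely small scales in an arbitrarily short time.

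This scenario goes back to Lorenz \cite{Lor}. For the \emph{incompressible} Euler system, Vishik \cite{Vis} obtained non--uniqueness from an unstable vortex in the presence of a force. The force was recently removed by Choi \cite{Choi} and by Hou, Qin, Song, and Zhang \cite{HQSZ1,HQSZ2}, see also Coiculescu \cite{Coi}. The work closest to ours is \cite{HQSZ1}, where instability is passed across scales in an array of vortices with zero circulation. We claim no novelty for this principle.

The incompressible results do not transfer to \eqref{i1}, for two reasons. First, in the incompressible plane, conservation of vorticity provides existence and compactness. A compressible flow may develop shocks, and the low regularity existence theory, see Zhang \cite{Zha}, requires derivatives of the vorticity. Here the vorticity is unbounded, and the small rings must be followed long after they have broken up. We prove a \emph{Lifespan Lemma} showing that such vorticity does not steepen sound waves into shocks. Second, every ring emits sound, which could cancel the weak signal passed from one ring to the next. We therefore prove a \emph{Cascade Lemma} that holds for any flow with sufficiently small divergence.

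Section \ref{M} contains the main results. The two lemmas are proved in Sections \ref{L} and \ref{C}, which are independent of each other. They are combined in Section \ref{A}.

\section{Preliminaries, main results}
\label{M}

We write $\|\cdot\|_q$ for the $L^q$ norm in the space variable, and we sum over repeated indices.

\begin{Definition}
A pair $[\vr,\vu]$ is an \emph{almost Lipschitz solution} in $[0,T]\times\Omega$ if:
\begin{itemize}
\item $\vr\in C^1([0,T]\times\Ov\Omega)$, $\vr>0$, and $\vu\in C^\alpha([0,T]\times\Ov\Omega)$ for all $\alpha<1$;
\item $\partial_t\vu,\nabla\vu\in L^\infty(0,T;L^q(\Omega))$ for all $q<\infty$;
\item \eqref{i1} holds a.e., and \eqref{i2} holds pointwise.
\end{itemize}
\end{Definition}

By the chain rule, such a solution satisfies \eqref{i3} as an equality. It is Lipschitz in time with values in every $L^q$, $q<\infty$, and it belongs to $L^\infty(0,T;BV(\Omega))$.

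\subsection{Main results, non--uniqueness of almost Lipschitz solutions}

\begin{Theorem}\label{MT1}
Let $\vr_*>0$ and $T>0$. Let $\Omega\subset\R^2$ be a bounded domain containing the closed disc $\{|x|\le T\sqrt{p'(\vr_*)}\}$.

Then there are constants $A>1$ and $C$ such that for any $0<R<1/2$ there exist rotationally symmetric data $[\vr_0,\vu_0]$, smooth away from the origin,
\[
[\vr_0,\vu_0]=[\vr_*,0]\ \mbox{for}\ |x|\ge R,\qquad |\nabla\vr_0|\le1,\qquad |\nabla\vu_0(x)|\le C\big|\log|x|\big|^A,
\]
with the following properties.
\begin{itemize}
\item $[\vr_0,\vu_0]$ is a stationary almost Lipschitz solution.
\item Problem \eqref{i1}, \eqref{i2} has a continuum of almost Lipschitz solutions in $[0,T]\times\Omega$, no two of which coincide on an interval $[0,\tau]$, $\tau>0$.
\item Each of these solutions equals $[\vr_*,0]$ near $\partial\Omega$, is a uniform limit of $C^\infty$ solutions of \eqref{i1}, and satisfies
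\begin{equation}\label{mod}
|\vu(t,x)-\vu(t',x')|\le C\,d\,|\log d|^{A+1}\quad\mbox{if}\quad d=|t-t'|+|x-x'|\le\tfrac12 .
\end{equation}
\end{itemize}
\end{Theorem}

\begin{Remark}
Every bounded planar domain is allowed if $T$ is small, and every $T$ is allowed in $\R^2$. The same flows, independent of $x_3$, solve the three--dimensional problem in $\Omega\times(0,1)$. With constant entropy, they solve the complete Euler system of gas dynamics, and all entropy inequalities hold as equalities.
\end{Remark}

\begin{Remark}
The theorem is false with $A=1$. In that case $\|\nabla\vu_0\|_q\le Cq$. The relative energy $\mathcal R$ of any almost Lipschitz solution with respect to the stationary one then obeys $\mathcal R(t)\le Cq\int_0^t\mathcal R^{1-1/q}$, and $\mathcal R=0$ by the argument of Yudovich \cite{Yud}. Thus the result is optimal up to the power of the logarithm. Our $A$ is large, and we do not determine its best value.
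\end{Remark}

\subsection{Density of the data}

\begin{Theorem}\label{MT2}
Let $\Omega$ be a bounded planar domain or a flat two--dimensional torus. Let $[\tilde\vr,\tilde\vu]$, $\tilde\vr>0$, be a $C^\infty$ solution of \eqref{i1}, \eqref{i2} on some time interval. Let $x_0\in\Omega$, $q<\infty$, and $\ep>0$.

Then the data of $[\tilde\vr,\tilde\vu]$ can be changed inside the disc $\{|x-x_0|<\ep\}$, by less than $\ep$ in $W^{1,q}(\Omega)$, so that for some $T'>0$ the new data generate a continuum of almost Lipschitz solutions in $[0,T']\times\Omega$. No two of them coincide on an interval $[0,\tau]$, $\tau>0$.
\end{Theorem}

In particular, on the torus such data are dense among all $W^{1,q}$ data with positive density, $2<q<\infty$.

\section{Lifespan lemma}
\label{L}

In this section we work on a torus $\T=\R^2/(\ell\mathbb Z)^2$. Put
\[
h=\int_{\vr_*}^\vr\frac{\sqrt{p'(z)}}z\dd z,\qquad c=\sqrt{p'(\vr)}=c(h),\qquad U=(h,\vu).
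\]
For smooth solutions, \eqref{i1} is equivalent to
\begin{equation}\label{sym}
DU+JU=0,\qquad D=c^{-1}(\partial_t+\vu\cdot\nabla),\qquad J(g,\vw)=(\Div\vw,\nabla g).
\end{equation}
We use the classical theory of symmetric hyperbolic systems, see Majda \cite{Maj}. Smooth data generate a unique smooth solution, and disturbances travel with speed at most $\sup(|\vu|+c)$. While $U$ stays in a compact subset of the state space,
\begin{equation}\label{H3}
\frac{\rm d}{{\rm d}t}\|U\|_{H^3}\le C\|\nabla U\|_\infty\|U\|_{H^3},
\end{equation}
and the solution can be continued as long as its $H^3$ norm is bounded.

We denote $U^{(k)}=(h^{(k)},\vu^{(k)})=D^kU$. By \eqref{sym}, $U^{(k)}(0)$ is a local differential expression in the data.

\begin{Lemma}[Lifespan Lemma]\label{LL}
Given $T,A,M>0$, there are $\ep_0>0$ and $C$ such that the following holds. Let smooth data on $\T$ satisfy $\|\curl\vu(0)\|_q\le Mq^A$ for all $q\ge2$, and
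\begin{equation}\label{small}
\|U(0)\|_\infty+\|\curl\vu(0)\|_{12}+\|U^{(1)}(0)\|_{W^{1,4}}+\|U^{(2)}(0)\|_4+\|U^{(3)}(0)\|_2\le\ep\le\ep_0 .
\end{equation}
Then the solution is smooth on $[0,T]$, and on this interval
\begin{equation}\label{Y}
Y:=\|U\|_\infty+\|\nabla\vu\|_{12}+\|U^{(1)}\|_{W^{1,4}}+\|U^{(2)}\|_4\le C\ep,\qquad \|\nabla\vu\|_q\le Cq^{A+1}\ \mbox{for all}\ q\ge2.
\end{equation}
\end{Lemma}

A sound wave of frequency $\lambda$ may meet a strain of size $(\log\lambda)^{A+1}$. The usual energy estimate would then lose infinitely many derivatives. We correct the energy by a term that reduces the effective strain to a power of $\log\log\lambda$. The tools have familiar origins: commuting with material derivatives (e.g. \cite{LiLu}), estimates with loss for non--Lipschitz coefficients \cite{CoLe}, and normal forms \cite{Sha}.

\subsection{A linear estimate for sound waves}

Let $\mathcal H$ be the space of pairs $W=(g,\vw)\in L^2(\T)$ such that $g$ has zero mean and $\vw$ is a gradient. Let $\Pi$ be the orthogonal projection onto $\mathcal H$. Then $J\Pi=\Pi J=J$, and $J$ is invertible on $\mathcal H$:
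\[
J^{-1}(g,\vw)=(\Delta^{-1}\Div\vw,\nabla\Delta^{-1}g),\qquad \|J^{-1}W\|_2\simeq\|W\|_{H^{-1}} .
\]
For a solenoidal field $\vv$ and constants $k,l$, define on $\mathcal H$
\[
\Cc_{k,l}(\vv)(g,\vw)=\Pi\big(k\,\partial_jv^i\,\partial_i\partial_j\Delta^{-1}g,\ l\,w^i\nabla v^i\big).
\]
Put $W_0=W$ and $W_i=\partial_iJ^{-1}W$ for $i=1,2$, and write $W_i=(g_i,\vw_i)$. We have
\begin{align}
J(\vv\cdot\nabla J^{-1}W)&=\Pi(\vv\cdot\nabla W)+\Cc_{1,1}(\vv)W,\label{id1}\\
J^{-1}\Cc_{k,l}(\vv)J&=\Cc_{l,k}(\vv)^*,\label{id2}\\
\langle\Cc_{k,l}(\vv)W,W\rangle&=\int_\T\nabla\vv:\big(l\,\vw_0\otimes\vw_0+k\,\vw_1\otimes\vw_1+k\,\vw_2\otimes\vw_2\big)\dd x.\label{id3}
\end{align}
Identity \eqref{id1} is the Leibniz rule. Since $\Div\vv=0$, both sides of \eqref{id2} map $(g,\vw)$ to
\[
\big(l\,\Delta^{-1}\partial_i\partial_j(g\,\partial_jv^i),\ k\,\nabla\Delta^{-1}\Div(\vw\cdot\nabla\vv)\big).
\]
For \eqref{id3}, let $\mathbb M=\nabla^2\Delta^{-1}g$. The Cayley--Hamilton theorem gives $\vw_1\otimes\vw_1+\vw_2\otimes\vw_2=\mathbb M^2=g\mathbb M-(\det\mathbb M)\mathbb I$, and $\nabla\vv:\mathbb I=0$.

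We also need Calder\'on's commutator estimate (\cite{Cal}, see also \cite{Tay}): if $\mathcal P$ is a Fourier multiplier whose symbol is smooth and homogeneous of degree zero away from the origin, then
\begin{equation}\label{cal}
\|[\mathcal P,a]\partial_jf\|_2\le C\|a\|_{W^{1,\infty}}\|f\|_2 .
\end{equation}

\begin{Lemma}\label{lin}
Let $B\ge1$. Let $\vv$, $\vc e$, and $c>0$ be smooth on $[0,T]\times\T$, with $\Div\vv=0$. Suppose that, at all times, $\|\nabla\vv\|_q\le Mq^B$ for $q\ge2$, and
\[
\|\vv\|_\infty+\|(\partial_t+(\vv+\vc e)\cdot\nabla)\vv\|_\infty+\|\vc e\|_{W^{2,4}}+\|c\|_{W^{2,4}}+\|c^{-1}\|_\infty+\|\partial_tc\|_\infty\le M .
\]
Let $\mathcal B=\sum_ja_j\mathcal P_j$, with a fixed finite family of multipliers as in \eqref{cal} and smooth matrices $a_j$, $\|a_j\|_{W^{1,4}}\le M$. If smooth $\mathcal H$--valued functions $W$, $G$ satisfy
\begin{equation}\label{W}
\partial_tW+\Pi\big[(\vv+\vc e)\cdot\nabla W+cJW\big]+\Cc_{4,3}(\vv)W=\Pi\mathcal BW+G,
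\end{equation}
then
\[
\sup_{[0,T]}\|W\|_{H^{-1/2}}\le C(M,B,T)\,\mathcal D,\qquad \mathcal D=\|W(0)\|_2+\int_0^T\|G\|_2\dd t .
\]
\end{Lemma}

\begin{proof}
Let $\vv_\lambda=\eta_\lambda*\vv$ be the spatial mollification at scale $1/\lambda$, $\lambda\ge8$. The inequalities of Young and Morrey with $q=\log\lambda$ give
\begin{equation}\label{mol}
\|\nabla\vv_\lambda\|_\infty+\lambda\|\vv-\vv_\lambda\|_\infty\le C\log^B\lambda .
\end{equation}
Denote by $\eqref{W}_\lambda$ the equation \eqref{W} with $\vv$ replaced by $\vv_\lambda$. We claim that for $\lambda\ge\lambda_0(M,B,T)$ its solutions satisfy
\begin{equation}\label{loss}
\sup_{[0,T]}\|W\|_{H^s}\le C\lambda^{1/10}\Big(\|W(0)\|_{H^s}+\int_0^T\|G\|_{H^s}\dd t\Big),\qquad s=0,-1.
\end{equation}

\emph{Step 1: a common form for $s=0$ and $s=-1$.} Multiplication by a $W^{1,4}$ function is bounded on $H^1$, hence on $H^{-1}$. Therefore $\mathcal B$ and $[J,c]$ are bounded on $H^{-1}$, and $[J,\vc e\cdot\nabla]$ is bounded from $L^2$ to $H^{-1}$. By \eqref{id1} and \eqref{id2}, $J^{-1}W$ solves an equation like $\eqref{W}_\lambda$, with $\Cc_{2,3}^*$ in place of $\Cc_{4,3}$, an $L^2$--bounded operator in place of $\mathcal B$, and the source $J^{-1}G$. So it suffices to prove the $L^2$ estimate for
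\begin{equation}\label{W2}
\partial_tW+\Pi\big[\vc a\cdot\nabla W+cJW\big]+\Cc W=G',\qquad \vc a=\vv_\lambda+\vc e,\qquad \|G'\|_2\le C\|W\|_2+\|G\|_2,
\end{equation}
where $\Cc$ is $\Cc_{4,3}(\vv_\lambda)$ or $\Cc_{2,3}(\vv_\lambda)^*$. Write $\mathcal N=\|W\|_2^2+\|G\|_2\|W\|_2$. Since $\Div\vc a$ and $\nabla c$ are bounded, \eqref{id3} gives
\begin{equation}\label{en}
\frac12\frac{\rm d}{{\rm d}t}\|W\|_2^2=-\sum_{i=0}^2k_i\int_\T\nabla\vv_\lambda:\vw_i\otimes\vw_i\dd x+O(\mathcal N)
\end{equation}
with constants $k_i\in\{2,3,4\}$. Next apply to \eqref{W2} the multipliers $\Pi$ and $\partial_iJ^{-1}\Pi$, which commute with $J$. By \eqref{cal} and \eqref{mol},
\begin{equation}\label{Wi}
\|(\partial_t+\vc a\cdot\nabla+cJ)W_i\|_2\le C\big(\log^B\lambda\,\|W\|_2+\|G\|_2\big),\qquad i=0,1,2.
\end{equation}

\emph{Step 2: the corrected energy.} Set $\lambda'=\log^{2B}\lambda$ and $\vc b=\vv_\lambda-\vv_{\lambda'}$. For large $\lambda$,
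\begin{equation}\label{b}
\Div\vc b=0,\qquad \|\vc b\|_\infty\le\log^{-B}\lambda,\qquad \|(\partial_t+\vc a\cdot\nabla)\vc b\|_\infty\le C .
\end{equation}
The first bound follows from \eqref{mol}. For the second, let $\vu=\vv+\vc e$ and write
\[
(\partial_t+\vu\cdot\nabla)\vv_\lambda=\eta_\lambda*\big[(\partial_t+\vu\cdot\nabla)\vv\big]+\int\eta_\lambda(y)\big(\vu(x)-\vu(x-y)\big)\cdot\nabla\vv(x-y)\dd y .
\]
The integral is at most $C\lambda^{-1/2}\|\vu\|_{C^{1/2}}\|\eta_\lambda\|_{4/3}\|\nabla\vv\|_4\le C$. The same holds for $\lambda'$, and $|(\vu-\vc a)\cdot\nabla\vc b|\le C\lambda^{-1}\log^{2B}\lambda$.

For each fixed $i$, \eqref{Wi} and \eqref{b} yield
\begin{align*}
\frac{\rm d}{{\rm d}t}\int_\T c^{-1}g_i\,\vc b\cdot\vw_i\dd x
&=-\int_\T\big[(\vc b\cdot\vw_i)\Div\vw_i+g_i\,\vc b\cdot\nabla g_i\big]\dd x+O(\mathcal N)\\
&=\int_\T\nabla\vc b:\vw_i\otimes\vw_i\dd x+O(\mathcal N).
\end{align*}
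In the last step we integrated by parts, using $\Div\vc b=0$ and $\vw_i\cdot\nabla\vw_i=\frac12\nabla|\vw_i|^2$. The quantity
\[
E=\frac12\|W\|_2^2+\sum_{i=0}^2k_i\int_\T c^{-1}g_i\,\vc b\cdot\vw_i\dd x
\]
is comparable to $\|W\|_2^2$ by \eqref{b}. In its derivative, the field $\vv_\lambda$ of \eqref{en} is replaced by $\vv_{\lambda'}$. Hence
\[
\frac{{\rm d}E}{{\rm d}t}\le C(\log\log\lambda)^BE+C\|G\|_2E^{1/2}.
\]
Since $\exp(CT(\log\log\lambda)^B)\le\lambda^{1/10}$ for large $\lambda$, this proves \eqref{loss}.

\emph{Step 3: summation.} For $\lambda=2^j\lambda_0$, let $W^\lambda$ solve $\eqref{W}_\lambda$ with datum $W(0)$ and source $G$. It exists and is smooth, because the equation is symmetric hyperbolic with smooth coefficients, up to operators of order zero. By \eqref{loss}, $\|W^\lambda\|_2\le C\lambda^{1/10}\mathcal D$. For any solenoidal $\vc d$ and $Z\in\mathcal H$, identity \eqref{id1} shows that
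\[
\|\Pi(\vc d\cdot\nabla Z)+\Cc_{4,3}(\vc d)Z\|_{H^{-1}}\le C\|\vc d\|_\infty\|Z\|_2 .
\]
Take $\vc d=\vv_{2\lambda}-\vv_\lambda$, so that $\|\vc d\|_\infty\le C\lambda^{-9/10}$. Then \eqref{loss} with $s=-1$ gives $\|W^{2\lambda}-W^\lambda\|_{H^{-1}}\le C\lambda^{-7/10}\mathcal D$. Interpolation with the $L^2$ bound gives
\[
\|W^{2\lambda}-W^\lambda\|_{H^{-1/2}}\le C\lambda^{-3/10}\mathcal D .
\]
The same argument with $\vc d=\vv-\vv_\lambda$ and $Z=W$ shows that $W^\lambda\to W$ in $H^{-1}$. Summing over $j$ completes the proof.
\end{proof}

\subsection{Proof of the Lifespan Lemma}

Fix $y_0\in(0,1]$ such that $|h|\le y_0$ confines $\vr$ to $[\vr_*/2,2\vr_*]$. Consider an interval $[0,T']\subset[0,T]$ on which the solution is smooth and $\Ov Y:=\sup_{[0,T']}Y\le y_0$. We shall prove
\begin{equation}\label{boot}
\Ov Y\le C\big(\ep+\Ov Y^2\big)
\end{equation}
with $C$ independent of $T'$.

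\subsubsection{The coefficients}

By \eqref{sym}, $\Div\vu=-h^{(1)}$ and $\nabla h=-\vu^{(1)}$. The ratio $\curl\vu/\vr$ is constant along trajectories. Hence $\|\curl\vu(t)\|_q\le C\|\curl\vu(0)\|_q$, uniformly in $2\le q\le\infty$. Write
\[
\vu=\vv+\vc e,\qquad \vc e=-\nabla\Delta^{-1}h^{(1)} .
\]
The Calder\'on--Zygmund inequality gives $\|\nabla\vv\|_q\le Cq^{A+1}$. The functions $\vc e$ and $c$ are bounded in $W^{2,4}$, and $\partial_tc$ is bounded. Since
\begin{equation}\label{dtU}
\partial_tU^{(1)}=cU^{(2)}-\vu\cdot\nabla U^{(1)}
\end{equation}
is bounded in $L^4$, the field $\partial_t\vc e$ is bounded in $W^{1,4}\subset L^\infty$. Thus $(\partial_t+\vu\cdot\nabla)\vv=c\vu^{(1)}-(\partial_t+\vu\cdot\nabla)\vc e$ is bounded. So $\vv$, $\vc e$, $c$ satisfy the hypotheses of Lemma \ref{lin} with $B=A+1$.

\subsubsection{Material derivatives}

Applying $D$ repeatedly to \eqref{sym}, we get
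\begin{equation}\label{Fk}
U^{(k+1)}+JU^{(k)}=F_k,\qquad F_0=0,\quad F_{k+1}=DF_k+[J,D]U^{(k)},
\end{equation}
where
\begin{equation}\label{com}
[\partial_j,D]=c^{-1}\partial_j\vu\cdot\nabla-\frac{c'}c\,\partial_jh\,D .
\end{equation}
Call a component of $U^{(k)}$ or of $\nabla U^{(k-1)}$, $k\ge1$, a \emph{factor of weight $k$}. A \emph{monomial} is a product of at least two factors and a smooth function of $h$. Its weight is the sum of the weights of its factors. By induction, $F_k$ is a sum of monomials of weight $k+1$. Since $\curl\vu^{(1)}=0$, the function $\curl\vu^{(2)}=[\curl,D]\vu^{(1)}$ is a sum of monomials of weight $3$.

Factors of weight one are bounded by $CY$ in $L^{12}$, and factors of weight two by $CY$ in $L^4$. Therefore
\begin{equation}\label{F12}
\|F_1\|_4+\|F_2\|_3+\|\curl\vu^{(2)}\|_3\le CY^2 .
\end{equation}
Likewise, each monomial of $F_3$ without a factor of weight three is bounded by $CY^2$ in $L^2$.

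The other monomials of $F_3$ are quadratic, so in computing them we may let $D$ commute with $\nabla$ and with functions of $h$. Put $\Gamma(\vc a,(g,\vw))=(\partial_ja^i\partial_iw^j,\ \partial_ig\,\nabla a^i)$. The first term of \eqref{com} contributes
\[
c^{-1}\big[3\Gamma(\vu,U^{(2)})+3\Gamma(\vu^{(1)},U^{(1)})+\Gamma(\vu^{(2)},U)\big].
\]
The second term contributes products of the form $U^{(1)}U^{(3)}$ and $U^{(2)}U^{(2)}$. Using $\nabla h=-\vu^{(1)}$, we arrive at
\begin{equation}\label{F3}
cF_3=\big(4\,\partial_ju^i\,\partial_i(\vu^{(2)})^j,\ 3\,\partial_ih^{(2)}\nabla u^i\big)+F'+F'',\qquad \|F''\|_2\le CY^2 .
\end{equation}
Each term of $F'$ is the product of a smooth function of $h$, a component of $U^{(1)}$, and a factor of weight three.

\subsubsection{The acoustic part}

Let $W=\Pi U^{(3)}$. By \eqref{Fk},
\[
U^{(3)}-W=(1-\Pi)F_2,\qquad \Pi U^{(2)}=J^{-1}(\Pi F_2-W).
\]
Moreover, $\nabla(1-\Pi)U^{(2)}$ is a singular integral of $\curl\vu^{(2)}$. Thus \eqref{F12} gives
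\begin{equation}\label{rep}
\|U^{(3)}-W\|_3+\|\nabla U^{(2)}+\nabla J^{-1}W\|_3\le CY^2 .
\end{equation}
Now apply $\Pi$ to the equation
\[
\partial_tU^{(3)}+\vu\cdot\nabla U^{(3)}+cJU^{(3)}=cF_3 .
\]
We have $JU^{(3)}=JW$. The scalar part of $U^{(3)}-W$ is constant in $x$, and its vector part $\vc z$ is solenoidal. Since $\Div(\vu\cdot\nabla\vc z)=\Div(\vc z\cdot\nabla\vu-\vc z\Div\vu)$,
\[
\|\Pi[\vu\cdot\nabla(U^{(3)}-W)]\|_2\le C\|\vc z\|_3\|\nabla\vu\|_{12}\le CY^2 .
\]
In \eqref{F3}, replace $U^{(3)}$ by $W$ and $\nabla U^{(2)}$ by $-\nabla J^{-1}W$. By \eqref{rep}, the error is at most $CY^2$ in $L^2$. The terms containing $\nabla\vv$ become $-\Cc_{4,3}(\vv)W$. Those containing $\nabla\vc e$, and those in $F'$, have coefficients bounded in $W^{1,4}$. Hence $W$ solves \eqref{W} with $\|G\|_2\le CY^2$, and Lemma \ref{lin} yields
\[
\|W\|_{H^{-1/2}}\le C\big(\ep+\Ov Y^2\big).
\]

\subsubsection{Conclusion}

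We bound the terms of $Y$, one after another, by $C(\ep+\Ov Y^2)$.
\begin{itemize}
\item By \eqref{rep}, the bound holds for $\|\nabla U^{(2)}\|_{H^{-1/2}}$. The mean of $U^{(2)}$ is that of $F_1$, and $H^{1/2}\subset L^4$. So it holds for $\|U^{(2)}\|_4$.
\item As $U^{(1)}\in\mathcal H$ and $JU^{(1)}=F_1-U^{(2)}$, it holds for $\|U^{(1)}\|_{W^{1,4}}$, hence for $\|U^{(1)}\|_\infty$.
\item It holds for $\|U\|_\infty$ by integration along trajectories, and for $\|\nabla\vu\|_{12}$ by the bounds on $\curl\vu$ and $\Div\vu$.
\end{itemize}
This proves \eqref{boot}. Since $Y(0)\le C\ep$, continuity gives \eqref{Y} for as long as the solution is smooth in $[0,T]$, provided $\ep_0$ is small.

In particular, $\nabla h$ and $\Div\vu$ stay bounded. So does $\curl\vu$, with a bound depending on the particular datum. The logarithmic inequality
\[
\|\nabla\vu\|_\infty\le C\big(1+\|\curl\vu\|_\infty+\|\Div\vu\|_\infty\big)\log\big(2+\|\vu\|_{H^3}\big)
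\]
and \eqref{H3} now exclude blow--up in $[0,T]$. Lemma \ref{LL} is proved.

\section{Cascade lemma}
\label{C}

In this section we work in $\R^2=\mathbb C$, with polar coordinates $y=re^{i\vartheta}$. The Biot--Savart operator is $Kw=\nabla^\perp\Delta^{-1}w$. An integer $m\ge3$ will be fixed shortly. A function or a vector field is called \emph{symmetric} if it is invariant under the rotation by $2\pi/m$. We put
\[
\An=\{1/2\le r\le2\},\qquad \An_0=\{0.9<r<1.1\},
\]
and we define the moment and the associated multipole field
\[
Q(w)=\int_{\R^2}\Ov y^{\,m}w\dd y,\qquad \vc k_Q=-\frac1{2\pi m}\nabla^\perp\re\big(Q\,\Ov y^{\,-m}\big).
\]

Let $w$ be real, bounded, symmetric, and compactly supported. In the expansion of $\log|y-y'|$ in powers of $y'/y$ or $y/y'$, only the powers divisible by $m$ contribute to $Kw$. Together with the Cauchy estimates, this gives the following facts.
\begin{itemize}
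\item[(K1)] If $\int w=0$ and $w=0$ for $r>R$, then $|Kw|\le C\|w\|_1R^mr^{-m-1}$ for $r\ge2R$.
\item[(K2)] If $\int w=0$, $w=0$ for $r>2$, and $|Kw|\le E$ for $r=3$, then $|Q(w)|\le CE$, and $|Kw-\vc k_{Q(w)}|\le CEr^{-2m-1}$ for $r\ge4$.
\item[(K3)] If $w$ is supported in $\An$, then $|Kw|\le C\|w\|_\infty r^{m-1}$ for $r\le1/4$.
\item[(K4)] In all cases, $|\nabla\Delta^{-1}w|\le C\|w\|_\infty r$.
\end{itemize}
The last bound is due to Elgindi and Jeong \cite{EJ}. It holds because the symmetrized kernel is $O(|y|^{m-1}|y'|^{-m})$ for $|y'|\ge2|y|$, and $m\ge3$.

\subsection{An unstable ring}

Let $X$ be the space of real symmetric elements of $H^{-1}(\R^2)$ that are supported in $\An$ and have zero integral. Consider a vortex $\Ov\vv=V(r)y^\perp\in C_c^\infty(\An_0)$ with vorticity $\Ov w$. Note that $\int\Ov w=0$, and that $K\Ov w=\Ov\vv$ vanishes outside $\An_0$. The linearized vorticity operator on $X$ is
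\[
Lw=-\Ov\vv\cdot\nabla w-Kw\cdot\nabla\Ov w .
\]

\begin{Lemma}\label{ring}
There exist $m\ge3$, a vortex $\Ov\vv$ as above, a number $\mu\in\mathbb C$ with $\sigma=\re\mu>0$, a smooth complex function $\phi$ supported in $\An_0$, and a bounded $\R$--linear map $a:X\to\mathbb C$ such that
\begin{equation}\label{sg}
\big\|e^{sL}w-\re\big(a(w)e^{\mu s}\phi\big)\big\|_X\le Ce^{\sigma s/2}\|w\|_X,\qquad s\ge0 .
\end{equation}
Moreover, there are $\gamma\ne0$ and a real symmetric $\chi\in C^\infty_c(\An_0)$ such that, for all $z\in\mathbb C$,
\begin{equation}\label{nd}
Q(\re(z\phi))=z,\qquad a(-\vc k_z\cdot\nabla\Ov w)=\gamma z,\qquad a(\Delta\chi)=1 .
\end{equation}
\end{Lemma}

The vortex is Rayleigh's triangular jet \cite{Ray}, smoothed and bent into a thin ring. Smoothing a piecewise constant unstable vorticity is also the approach of \cite{CFMS}.

\begin{proof}
\emph{Step 1: reduction to eigenvalues.} The operator $-\Ov\vv\cdot\nabla$ generates a group on $X$ with norm $O(1+|s|)$. The second term of $L$ maps $X$ boundedly into $L^2(\An)$, so it is compact on $X$. A compact perturbation of the generator preserves the essential growth bound. Hence, for each $b>0$, the spectrum of $L$ in $\{\re z\ge b\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $e^{sL}=O(e^{bs})$ on the complementary spectral subspace, see \cite[Sections IV.2, V.3]{EN}.

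Put $\xi=m\log r$ and $V=\mathcal V(\xi)/m$. Here $\mathcal V$ is the mollification of $(1-|\xi|)_+$ at scale $1/m$ by a non--negative kernel. For large $m$, the region $\{|\xi|\le2\}$ contains the support of $\Ov\vv$ and lies in $\An_0$. We have
\[
r\,\partial_r\Ov w=m\beta(\xi),\qquad \beta=\mathcal V''+\frac2m\mathcal V' .
\]
As $m\to\infty$, the positive and negative parts $\beta_\pm$ converge weakly, as measures, to $\delta_{-1}+\delta_1$ and $2\delta_0$.

The operator $L$ preserves the angular modes $w=r^{-2}f(\xi)e^{ijm\vartheta}$. It vanishes for $j=0$, and the modes $\pm j$ are complex conjugate. For $j\ge1$ it acts on $f$ as $-i\mathcal L_j$, where
\[
\mathcal L_jf=j\mathcal Vf+\tfrac12\beta\Psi,\qquad \Psi=e^{-j|\cdot|}*f .
\]
So we look for eigenvalues $\zeta$ of $\mathcal L_j$ with $\im\zeta>0$. An eigenfunction satisfies
\begin{equation}\label{fg}
f=\beta g,\qquad g=\frac{\Psi}{2(\zeta-j\mathcal V)} .
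\end{equation}
It is therefore smooth, and $|\zeta|\le j+\frac12\|\beta\|_1$.

\emph{Step 2: high modes.} Multiply $(\zeta-j\mathcal V)g=\Psi/2$ by $\Ov f\,{\rm sgn}\,\beta$, integrate, and take imaginary parts. Pairs of points at which $\beta$ has the same sign give a real contribution. The Cauchy--Schwarz inequality for the other pairs, after division by $\int|\beta||g|^2$, gives
\[
\im\zeta\le\Big(\iint e^{-2j|\xi-\xi'|}\beta_+(\xi)\beta_-(\xi')\dd\xi\dd\xi'\Big)^{1/2}.
\]
The right--hand side decreases in $j$ and tends to $2e^{-j}$ as $m\to\infty$. Hence, given $j_0$, we have $\im\zeta\le3e^{-j_0}$ for all $j\ge j_0$ once $m$ is large.

\emph{Step 3: low modes.} For $\im\zeta>0$, let $\Psi$ be the solution of
\begin{equation}\label{ray}
\Psi''-j^2\Psi=-\frac{j\beta}{\zeta-j\mathcal V}\Psi,\qquad \Psi=e^{j\xi}\ \mbox{for}\ \xi\le-2 .
\end{equation}
For $\xi\ge2$ we have $\Psi=E_j(\zeta)e^{j\xi}+b_j(\zeta)e^{-j\xi}$. The eigenvalues are the zeros of the holomorphic function $E_j$, and the eigenspaces are one--dimensional. In integral form,
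\[
\Psi(\xi)=e^{j\xi}-\int\sinh\big(j(\xi-\xi')_+\big)\frac{\beta\Psi}{\zeta-j\mathcal V}(\xi')\dd\xi',\qquad
E_j=1-\frac12\int\frac{e^{-j\xi}\beta\Psi}{\zeta-j\mathcal V}\dd\xi .
\]
The kernel is Lipschitz on $[-2,2]^2$ and $\|\beta\|_1$ is bounded, so we may let $m\to\infty$, locally uniformly in $\zeta$. In the limit $\beta=\delta_{-1}-2\delta_0+\delta_1$, and the equation is a triangular system of three equations. Solving it gives
\[
E_j(\zeta)\to\frac{\det(\zeta-\mathbb M_j)}{\zeta^2(\zeta-j)},\qquad
\mathbb M_j=\begin{pmatrix}1/2&\eta/2&\eta^2/2\\-\eta&j-1&-\eta\\ \eta^2/2&\eta/2&1/2\end{pmatrix},\quad \eta=e^{-j}.
\]
One eigenvalue of $\mathbb M_j$ is $(1-\eta^2)/2$. The other two solve a real quadratic equation with discriminant
\[
\big(j-\tfrac32-\tfrac12\eta^2\big)^2-4\eta^2 .
\]
This is negative for $j=1$ and positive for $j\ge2$. So the limit functions have just one zero $\zeta_\infty$ in the upper half--plane. It is simple and belongs to $j=1$.

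Choose $j_0$ with $3e^{-j_0}<\frac14\im\zeta_\infty$, and then $m$ large. By Step 2 and Hurwitz's theorem, the operators $\mathcal L_j$, $j\ge1$, have exactly one eigenvalue $\zeta$ with $\im\zeta\ge\frac14\im\zeta_\infty$. It is a simple zero of $E_1$, and $\im\zeta>\frac12\im\zeta_\infty$. Set $\mu=-i\zeta$.

\emph{Step 4: non--degeneracy.} Take $j=1$, $\Psi$ from \eqref{ray}, and $f,g$ from \eqref{fg}. Since $\Psi\not\equiv0$, we have $b_1(\zeta)\ne0$. Evaluating $\Psi=e^{-|\cdot|}*f$ at $\xi=\pm2$ gives
\begin{equation}\label{mom}
\int e^{\xi}f\dd\xi=b_1(\zeta)\ne0,\qquad \int e^{-\xi}\beta g\dd\xi=1 .
\end{equation}
Differentiate \eqref{ray} in $\zeta$, multiply by $\Psi$, and integrate over $[-2,2]$. The result is $2\int fg=b_1(\zeta)E_1'(\zeta)\ne0$. The function $g$ is an eigenfunction of the transpose of $\mathcal L_1$, so $\zeta$ is algebraically simple. Thus \eqref{sg} holds with $\phi$ any non--zero multiple of $r^{-2}fe^{im\vartheta}$, and $a(w)$ the corresponding non--zero multiple of $\int ge^{-im\vartheta}w\dd y$.

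By the first relation in \eqref{mom} we can normalize $Q(\phi)=2$. As $Q(\Ov\phi)=0$, this gives the first identity in \eqref{nd}. The mode $j=1$ of $r^2\,\vc k_z\cdot\nabla\Ov w$ is a fixed non--zero multiple of $z\beta e^{-\xi}$, so the second relation gives the second identity. Finally, $g$ is a non--zero multiple of $r^m$ near the inner boundary of $\An_0$ and of $r^{-m}$ near the outer one. So $ge^{-im\vartheta}$ is not harmonic in $\An_0$, and a suitable $\chi=\re(\chi_0(r)e^{im\vartheta})$ gives the third identity.
\end{proof}

\subsection{A ring in an external field}

Suppose that a smooth $w(s)\in X$ with $\|w\|_\infty\le1$ solves
\begin{equation}\label{one}
\partial_s(\Ov w+w)+\Div\big[(\Ov w+w)(\Ov\vv+Kw+\vc f)\big]=0,
\end{equation}
where $\vc f$ is smooth and symmetric. Write $\|\vc f\|_*=\sup_{\An}(|\vc f|+|\Div\vc f|)$. Then
\begin{align}
w(s)&=e^{sL}w(0)-\int_0^se^{(s-s')L}\Div\big[\Ov w\,\vc f+w(Kw+\vc f)\big]\dd s',\label{duh}\\
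\|w(s)\|_\infty&\le e^{\sigma s/2}\|w(0)\|_\infty+C\int_0^se^{\sigma(s-s')/2}\big(\|w\|_X+\|\vc f\|_*\big)\dd s'.\label{inf}
\end{align}
The first relation is Duhamel's formula. For the second, the derivative of $w$ along the characteristics of \eqref{one} equals $-(Kw+\vc f)\cdot\nabla\Ov w-(\Ov w+w)\Div\vc f$. Interpolating $Kw$ between $C^{1/2}(\An)$ and $L^2(\An)$ gives $|Kw\cdot\nabla\Ov w|\le\frac\sigma2\|w\|_\infty+C\|w\|_X$, and Gronwall's lemma applies. The combined use of a weak and a strong norm is standard in nonlinear instability, cf. \cite{BGS}.

\subsection{Passing the instability from ring to ring}

Given $\Lambda>1$, $A>1$, and $\nu>0$, define
\begin{equation}\label{par}
\lambda_n=\Lambda^n,\qquad r_n=\exp\big(-\lambda_n^{1/A}\big),\qquad \kappa_n=\frac{r_{n+1}}{r_n},\qquad \tau_n=\nu\frac{|\log r_n|}{\lambda_n}.
\end{equation}
The $n$--th ring will have radius $r_n$ and vorticity of size $\lambda_n$. Note that $\tau_n\searrow0$, and that $\kappa_n$ and $\kappa_{n-1}$ are fixed positive powers of $r_n$. For $n_0\le N\le\infty$ put
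\[
\Ov\vu_N(x)=\sum_{n=n_0}^N\lambda_nr_n\Ov\vv(x/r_n).
\]

\begin{Lemma}[Cascade Lemma]\label{CL}
There are $\delta>0$ and $\Lambda>1$ such that for every $0<\nu\le1/(20\sigma)$ one can find $A>1$ and $n_*$ with the following property. Let $n_*\le n_0\le N<\infty$. Let $\vu$ be a smooth, symmetric, compactly supported field on $[0,\tau_{n_0}]\times\R^2$, and let $\omega=\curl\vu$. Suppose that $\partial_t\omega+\Div(\omega\vu)=0$, and
\begin{gather}
\vu(0,x)=\Ov\vu_N(x)+\kappa_N\lambda_Nr_N(\nabla^\perp\chi)(x/r_N),\label{dat}\\
\|\Div\vu(t)\|_\infty\le r_n^{1/10}\quad\mbox{for}\ 0\le t\le\tau_n,\ n_0\le n\le N.\label{noise}
\end{gather}

Then for every $n_0\le n\le N$ there is $t_n\in[0,\tau_n]$ such that
\begin{equation}\label{trig}
\Big|\int_\An\Ov y^{\,m}\,\omega(t_n,r_ny)\dd y\Big|\ge\frac12\delta\lambda_n .
\end{equation}
\end{Lemma}

The lower bound and the time $\tau_n$ do not depend on $N$. We take $\Lambda$ close to one, so that neighbouring rings are almost in resonance. The signal that a ring emits during its linear growth then outweighs anything it emits after breaking up.

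\subsubsection{Constants and notation}

Below, $C$ denotes constants depending only on the objects of Lemma \ref{ring}. One more such constant, $C_0$, is fixed in Section \ref{close}. The constants implicit in $O(\cdot)$ may also depend on $C_0$. We take $\delta$ small in terms of all of these, and we set
\[
\Lambda=1+\delta^2 .
\]
Next, we take $A$ so large that
\begin{equation}\label{sum}
\frac{m+3}\sigma\sum_{k\ge n}\frac{|\log\kappa_k|}{\lambda_k}=\frac{m+3}\sigma\cdot\frac{\Lambda^{1/A}-1}{1-\Lambda^{1/A-1}}\cdot\frac{|\log r_n|}{\lambda_n}\le\tau_n .
\end{equation}
The number $n_*$ is chosen last. The symbol $o(1)$ refers to $n_*\to\infty$, uniformly in all indices and times.

Write $\omega=\sum_k\omega_k$, where $\omega_k$ solves $\partial_t\omega_k+\Div(\omega_k\vu)=0$ and starts from the part of $\omega(0)$ in $r_k\An_0$. Each $\omega_k$ is symmetric and has zero integral. By \eqref{noise},
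\begin{equation}\label{mass}
\|\omega_k\|_1\le C\lambda_kr_k^2,\qquad \|\omega_k\|_\infty\le C\lambda_k,\qquad\mbox{whence}\quad\|K\omega_k\|_\infty\le C\lambda_kr_k .
\end{equation}
The \emph{variables of ring $k$} are $y=x/r_k$ and $s=\lambda_kt$. Put
\[
w_k=\lambda_k^{-1}\omega_k(t,r_ky)-\Ov w,\qquad z_k=\lambda_k^{-1}\sum_{j>k}\omega_j(t,r_ky),\qquad Q_k=Q(w_k+z_k).
\]
Since $\vu=K\omega+\nabla\Delta^{-1}\Div\vu$, the function $w_k$ solves \eqref{one}. Its external field $\vc f_k$ has three parts: the inner field $Kz_k$, the field of the rings $j<k$, and the rescaled field $\nabla\Delta^{-1}\Div\vu$.

\subsubsection{The induction hypothesis}

Put $t_{N+1}=0$. By downward induction on $n$ we find $\alpha_n\in\mathbb C\setminus\{0\}$ with the following properties. Let
\[
\E_n(t)=|\alpha_n|e^{\sigma\lambda_nt},\qquad\mbox{and define $t_n$ by}\quad\E_n(t_n)=\delta .
\]
Then
\begin{equation}\label{gap}
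\tfrac12|\log\kappa_n|\le\sigma\lambda_n(t_n-t_{n+1})\le(m+3)|\log\kappa_n|,
\end{equation}
and for $0\le t\le t_n$:
\begin{itemize}
\item[(a)] $z_n$ is supported in $\{r\le1/4\}$, and for $n_0\le k\le n$ the function $w_k$ is supported in $\An$ with $\|w_k\|_\infty\le C_0\E_n$;
\item[(b)] $|Kz_n|\le\sqrt\delta\,\E_n$ for $r\ge1/2$;
\item[(c)] $\|w_n-\re(\alpha_ne^{\mu\lambda_nt}\phi)\|_X\le\sqrt\delta\,\E_n$ if $\lambda_n(t_n-t)\le\delta^{-3}$.
\end{itemize}
By \eqref{gap}, the time window in (c) lies in $[t_{n+1},t_n]$. By \eqref{gap} and \eqref{sum}, $t_n\le\tau_n$. Properties (a), (c) and \eqref{nd} imply \eqref{trig}, so the induction proves the lemma.

Fix $n$, and assume the statement for all larger indices. We use the variables of ring $n$ and write $\kappa=\kappa_n$, $s_*=\lambda_nt_{n+1}$.

\subsubsection{The resonant signal}

If $n=N$, set $\alpha_N=\kappa_N$. Then $z_N=0$, and \eqref{gap} is clear.

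Let $n<N$, so that $\E_{n+1}=\delta e^{\sigma\Lambda(s-s_*)}$. The induction hypothesis and (K2) give, for $s\le s_*$ and $r\ge1/2$,
\begin{equation}\label{early}
Kz_n=\Lambda\kappa^{m+2}\vc k_{Q_{n+1}}+O(\kappa^{2m+2}\E_{n+1}),\qquad Q_{n+1}=O(\E_{n+1}).
\end{equation}
In the window $0\le\Lambda(s_*-s)\le\delta^{-3}$, properties (b), (c), together with (K2) and \eqref{nd}, give more:
\[
Q_{n+1}=\alpha_{n+1}e^{\mu\Lambda s}\big(1+O(\sqrt\delta)\big).
\]
The function $e^{-\sigma s}\E_{n+1}$ is proportional to $e^{\sigma\delta^2s}$. The times before the window therefore carry at most the fraction $e^{-\sigma/(2\delta)}$ of its integral over $(-\infty,s_*)$. Consequently,
\[
\Big|\int_0^{s_*}e^{-\mu s}Q_{n+1}\dd s\Big|=\frac{e^{-\sigma s_*}}{|\mu|\delta}\big(1+O(\sqrt\delta)\big),\qquad
\int_0^{s_*}e^{-\sigma s}|Q_{n+1}|\dd s=\frac{e^{-\sigma s_*}}{\sigma\delta}\big(1+O(\sqrt\delta)\big).
\]
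We define
\[
\alpha_n=\gamma\Lambda\kappa^{m+2}\int_0^{s_*}e^{-\mu s}Q_{n+1}\dd s .
\]
Then, with $C$ independent of $C_0$,
\begin{equation}\label{env}
C^{-1}\E_n\le\delta^{-1}\kappa^{m+2}e^{\sigma(s-s_*)}\le C\E_n,\qquad
\kappa^{m+2}\int_0^{s_*}e^{-\sigma s}|Q_{n+1}|\dd s\le C|\alpha_n| .
\end{equation}
The factor $\delta^{-1}$ is the gain from resonance. The first relation implies \eqref{gap} for large $n_*$.

In both cases we now know that $t_n\le\tau_n$. Hence $\E_n\ge\delta e^{-\sigma\lambda_n\tau_n}\ge\delta r_n^{1/20}$, and \eqref{noise} becomes
\begin{equation}\label{noise2}
\|\Div\vu\|_\infty\le\delta^{-1}r_n^{1/20}\E_n\quad\mbox{on}\ [0,t_n].
\end{equation}

We prove (a) by continuity. It holds with room to spare at $t=0$ if $C_0\ge2\|\Delta\chi\|_\infty$. From now on we work on an interval $[0,t']\subset[0,t_n]$ on which (a) holds, and we improve it.

\subsubsection{The inner rings after their break--up}

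Let $n<N$ and $s\ge s_*$. By \eqref{mass}, $\|z_n\|_1\le C\kappa^2$ and $\|Kz_n\|_\infty\le C\kappa$. In $\{r\le1/4\}$, the rest of the rescaled velocity is $O(\E_n)\,r$, by (a), (K3), (K4), and \eqref{noise2}. Moreover $\int\E_n\dd s\le\delta/\sigma$. At $s=s_*$ the function $z_n$ is supported in $\{r\le2\kappa\}$. By Gronwall's lemma and \eqref{gap}, it stays supported in the disc of radius
\begin{equation}\label{rad}
C\kappa(1+s-s_*)\le C\kappa|\log\kappa|\le1/8 .
\end{equation}
Now (K1) and \eqref{env} give, for $r\ge1/2$,
\begin{equation}\label{late}
|Kz_n|\le C\kappa^{m+2}(1+s-s_*)^m\le C\delta\,e^{-\sigma(s-s_*)/2}\E_n .
\end{equation}
Together with \eqref{early}, this shows that $Kz_n=O(\delta\E_n)$ for $r\ge1/2$ on the whole interval. This is (b).

\subsubsection{The external fields}

Let $k\le n$, and use the variables of ring $k$. A ring $j\le n$, $j\ne k$, acts on $\An$ only through $w_j$, because $K\Ov w=0$ outside $\An_0$. By (K3) and (K1), its field is
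\[
O\big((r_k/r_j)^{m-2}\E_n\big)\ \mbox{if}\ j<k,\qquad O\big(\Lambda^{j-k}(r_j/r_k)^{m+2}\E_n\big)\ \mbox{if}\ j>k .
\]
If $k<n$, then by (b) and (K2) all the rings $j>n$ together obey the second bound with $j=n$. The potential part is controlled by (K4) and \eqref{noise2}. Therefore
\begin{equation}\label{ext}
\|\vc f_k\|_*=o(1)\E_n\ \mbox{for}\ k<n,\qquad \|\vc f_n-Kz_n\|_*=O\big(\kappa_{n-1}+\delta^{-1}r_n^{1/20}\big)\E_n .
\end{equation}
Let $\vc f^0=\Lambda\kappa^{m+2}\vc k_{Q_{n+1}}$ for $s<s_*$, and $\vc f^0=0$ for $s\ge s_*$. We have $\lambda_nt_n\le\nu|\log r_n|$, while $\kappa_{n-1}$ is a positive power of $r_n$. So \eqref{early}, \eqref{env}, \eqref{late}, and \eqref{ext} give
\begin{equation}\label{rem}
\|\vc f_n\|_*=O(\delta\E_n),\qquad \int_0^{\lambda_nt'}e^{-\sigma s}\|\vc f_n-\vc f^0\|_*\dd s=O(\delta)|\alpha_n| .
\end{equation}

\subsubsection{Closing the induction}
\label{close}

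By \eqref{sg}, $\|e^{sL}\|\le Ce^{\sigma s}$. For each $k\le n$, the quadratic source in \eqref{duh} is $O(\E_n^2)$ in $X$. In the time variable of ring $k$, $\E_n^2$ grows at a rate at least $2\sigma$. So this source contributes $O(\E_n^2)=O(\delta\E_n)$ to $\|w_k\|_X$.

For $k<n$ we have $w_k(0)=0$, and $\E_n$ grows at a rate at least $\sigma(1+\delta^2)$. By \eqref{ext},
\[
\|w_k\|_X\le\delta^{-2}o(1)\E_n+O(\delta\E_n)=O(\delta\E_n).
\]

For $k=n$, \eqref{rem} gives $\|w_n-w^0\|_X=O(\delta\E_n)$, where
\[
w^0(s)=e^{sL}w_n(0)-\int_0^se^{(s-s')L}(\vc f^0\cdot\nabla\Ov w)\dd s' .
\]
Here $w_N(0)=\kappa_N\Delta\chi$, and $w_n(0)=0$ for $n<N$. In both cases, \eqref{sg}, \eqref{nd}, \eqref{env}, and the definition of $\alpha_n$ yield
\[
\|w^0\|_X\le C\E_n,\qquad \big\|w^0-\re(\alpha_ne^{\mu s}\phi)\big\|_X\le Ce^{-\sigma(s-s_*)/2}\E_n\ \mbox{for}\ s\ge s_* .
\]
By \eqref{gap}, the exponential factor is $o(1)$ in the window of (c). This proves (c).

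For small $\delta$ we have shown that $\|w_k\|_X+\|\vc f_k\|_*\le C\E_n$ for all $k\le n$. Then \eqref{inf} gives $\|w_k\|_\infty\le C\E_n$, with $C$ independent of $C_0$. We fix $C_0=2\max\{C,\|\Delta\chi\|_\infty\}$, and the bound in (a) is improved by a factor of two.

It remains to improve the supports. The particles carrying $\Ov w+w_k$ start in $\An_0$ and have radial speed $O(\E_n)$. They move radially by $O(\delta)$, so they stay away from $\partial\An$. The support of $z_n$ lies in $\{r\le2\kappa\}$ for $s\le s_*$, and it is controlled by \eqref{rad} afterwards. Hence (a), (b), (c) hold up to $t_n$. Lemma \ref{CL} is proved.

\section{Applications}
\label{A}

We apply the two lemmas to a sequence of smooth solutions with more and more rings. The numbers $\delta$ and $\Lambda$ come from Lemma \ref{CL}. The number $\nu$ is specified in Section \ref{div}, and depends only on $p$, $\vr_*$, and $\Ov\vv$. It determines $A$. The index $n_0$ is chosen last, and is large.

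\subsection{Smooth approximate data}

For $n_0\le N\le\infty$, define a radial density $\Ov\vr_N$ by
\[
\int_{\vr_*}^{\Ov\vr_N(x)}\frac{p'(z)}z\dd z=-\int_{|x|}^\infty|\Ov\vu_N|^2\,\frac{{\rm d}r}r .
\]
This is possible because the right--hand side is $O(\lambda_{n_0}^2r_{n_0}^2)$. The pressure balances the centrifugal force, so $[\Ov\vr_N,\Ov\vu_N]$ is a stationary solution of \eqref{i1}. We denote it by $\Ov U_N$ in the variables \eqref{sym}. It is smooth if $N<\infty$. On the $n$--th ring,
\[
|\nabla\Ov\vr_N|\le C\lambda_n^2r_n,\qquad |\nabla\Ov\vu_N|\le C\lambda_n\le C\big|\log|x|\big|^A .
\]
Both gradients vanish off the rings. The data of Theorem \ref{MT1} are
\[
[\vr_0,\vu_0]=[\Ov\vr_\infty,\Ov\vu_\infty],\qquad 2r_{n_0}<R .
\]

Let $U_N=(h_N,\vu_N)$ be the smooth solution with initial density $\Ov\vr_N$ and initial velocity \eqref{dat}. We first consider it on a torus whose fundamental square contains $\Ov\Omega$, and we check the hypotheses of Lemma \ref{LL}. The logarithmic bound gives $\|\curl\vu_N(0)\|_q\le Mq^A$, with $M$ independent of $n_0$ and $N$.

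For the stationary solution, $D=c^{-1}\lambda_nV(|x|/r_n)\partial_\vartheta$ on the $n$--th ring. Hence, on that ring,
\[
\big|\Ov U_N^{(k)}\big|+r_n\big|\nabla\Ov U_N^{(k)}\big|\le C\lambda_n^{k+1}r_n,\qquad k=1,2,3,
\]
and these functions vanish off the rings. The perturbation in \eqref{dat} is solenoidal and is supported in the $N$--th ring. It does not change $U^{(1)}(0)=-JU(0)$. By \eqref{Fk}, it changes $U^{(2)}(0)$ only through the factors $\nabla\vu$ in $F_1$. So, on the $N$--th ring at $t=0$,
\[
\big|U_N^{(2)}\big|+r_N\big|\nabla U_N^{(2)}\big|\le C\lambda_N^3(r_N+\kappa_N),\qquad
\big|U_N^{(3)}\big|=\big|F_2-JU_N^{(2)}\big|\le C\lambda_N^4\Big(1+\frac{\kappa_N}{r_N}\Big).
\]
The $n$--th ring has area $O(r_n^2)$. Thus \eqref{small} holds for all $N$ with
\[
\ep=C\sum_{n\ge n_0}\lambda_n^4\big(r_n^{1/6}+\kappa_n\big),
\]
and $\ep\to0$ as $n_0\to\infty$.

By Lemma \ref{LL}, all $U_N$ are smooth on $[0,T]$ and satisfy \eqref{Y}. They vanish for
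\[
|x|\ge2r_{n_0}+\big(\sqrt{p'(\vr_*)}+C\ep\big)T,
\]
hence outside a fixed compact disc in $\Omega$. We may therefore regard them as solutions in $\Omega$ or in $\R^2$. By uniqueness of smooth solutions in $\R^2$, they are symmetric. We also take $n_0$ so large that $\tau_{n_0}\le T$.

\subsection{Smallness of the divergence}
\label{div}

We verify \eqref{noise}. Let $n_0\le n\le N$ and $Z=U_N-\Ov U_n$, where $\Ov U_n=(\Ov h_n,\Ov\vu_n)$. Then
\[
\partial_tZ+\vu_N\cdot\nabla Z+c(h_N)JZ=-(\vu_N-\Ov\vu_n)\cdot\nabla\Ov U_n-\big(c(h_N)-c(\Ov h_n)\big)J\Ov U_n .
\]
For large $n_0$ we have $\|\Div\vu_N\|_\infty+\|\nabla h_N\|_\infty\le1$ and $\|\nabla\Ov U_n\|_\infty\le1+\lambda_n\|\nabla\Ov\vv\|_\infty$. The energy estimate gives
\[
\|Z(t)\|_2\le e^{C_*\lambda_nt}\|Z(0)\|_2,
\]
where $C_*$ depends only on $p$, $\vr_*$, and $\Ov\vv$. We choose
\[
\nu=\min\Big\{\frac1{20\sigma},\frac1{4C_*}\Big\}.
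\]
The function $Z(0)$ is uniformly small and supported in $\{|x|\le2r_n\}$, so $\|Z(0)\|_2\le r_n$. Hence $\|Z(t)\|_2\le r_n^{3/4}$ for $t\le\tau_n$.

The function $\Div\vu_N=\Div(\vu_N-\Ov\vu_n)$ is bounded in $W^{1,4}\subset C^{1/2}$ by \eqref{Y}. Comparing it with its mollification at scale $d=r_n^{3/10}$, we get
\[
\|\Div\vu_N(t)\|_\infty\le C\big(d^{-2}\|Z(t)\|_2+d^{1/2}\big)\le Cr_n^{3/20}\le r_n^{1/10},\qquad t\le\tau_n .
\]
The vorticity of a smooth barotropic flow satisfies $\partial_t\omega+\Div(\omega\vu)=0$. So Lemma \ref{CL} applies, and $\curl\vu_N$ satisfies \eqref{trig} at some times $t_n^N\le\tau_n$, $n_0\le n\le N$.

\subsection{Passage to the limit}

By \eqref{Y} and \eqref{sym}, $\partial_t\vu_N$ and $\nabla\vu_N$ are bounded by $Cq^{A+1}$ in $L^\infty(0,T;L^q)$. By \eqref{dtU}, the functions $U_N^{(1)}$ are bounded in $W^{1,4}$ of space--time, hence equicontinuous. They determine $\partial_th_N$ and $\nabla h_N$. Along a subsequence, $\vu_N\to\vu$ uniformly, and the densities converge in $C^1$ to some $\vr$. The limit $[\vr,\vu]$ is an almost Lipschitz solution with the data $[\vr_0,\vu_0]$. Morrey's inequality in space--time, with $q=4+|\log d|$, gives \eqref{mod}.

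Passing to a diagonal subsequence, we may assume that $t_n^N\to t_n\le\tau_n$ for every $n\ge n_0$. Then $\curl\vu_N(t_n^N)\to\curl\vu(t_n)$ weakly in $L^2$, and \eqref{trig} gives
\[
I_n:=\int_\An\Ov y^{\,m}\,(\curl\vu)(t_n,r_ny)\dd y\ne0\qquad\mbox{for all}\ n\ge n_0 .
\]
For a rotationally symmetric field this integral vanishes. So $[\vr,\vu]$ differs from the stationary solution at each of the times $t_n\to0$.

Finally, rotate $[\vr,\vu]$ by an angle $\varphi\in[0,2\pi/m)$. The result is again a solution with the data $[\vr_0,\vu_0]$ and with all the properties listed above. The rotation multiplies $I_n$ by $e^{-im\varphi}$. Hence any two of these solutions differ at every $t_n$. This completes the proof of Theorem \ref{MT1}.

\subsection{Perturbation of smooth data}

It remains to prove Theorem \ref{MT2}. We may assume $x_0=0$. Let $[\vr_*,\vu_*]=[\tilde\vr,\tilde\vu](0,0)$, and write $B_R=\{|x|<R\}$. Take a cut--off function $\psi\in C_c^\infty(B_2)$, $0\le\psi\le1$, with $\psi=1$ on $B_1$. Replace the data by
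\[
\big(1-\psi(x/R)\big)[\tilde\vr,\tilde\vu](0,x)+\psi(x/R)[\vr_*,\vu_*] .
\]
The change is supported in $B_{2R}$, and its gradient is bounded independently of $R$. Its $W^{1,q}$ norm is therefore less than $\ep/2$ for small $R$. We also require $2R<\ep$ and $\Ov B_{4R}\subset\Omega$.

Extend the new data smoothly from $B_{4R}$ to the plane and solve the Cauchy problem. By finite speed of propagation, there is $T'>0$ such that for $t\le T'$ this solution agrees with $[\tilde\vr,\tilde\vu]$ near $\partial B_{3R}$ and equals $[\vr_*,\vu_*]$ in $B_{R/2}$. Gluing along $\partial B_{3R}$ gives a smooth solution in $[0,T']\times\Omega$.

Decrease $T'$ so that $(|\vu_*|+\sqrt{p'(\vr_*)})T'<R/8$, and apply Theorem \ref{MT1} in $[0,T']\times B_{R/8}$. If the radius of the vortex is small enough, its data are within $\ep/2$ of $[\vr_*,0]$ in $W^{1,q}$. For each of the resulting solutions $[\vr,\vu]$, the Galilean transform
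\[
[\vr,\vu_*+\vu](t,x-t\vu_*)
\]
solves \eqref{i1} and equals $[\vr_*,\vu_*]$ outside $B_{R/4}$. Inserting these flows in place of the constant state in $B_{R/2}$ gives the required continuum of solutions. Theorem \ref{MT2} is proved.

\end{document}
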